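\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A bound on the number of lines in a pencil of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count, with multiplicities, the lines contained in the fibers of a pencil of complex plane curves of degree $d>1$ with irreducible generic fiber. We prove that at most $3d$ lines remain after a suitable fiber is removed, so that there are at most $4d$ in all. The Hesse pencil has $4d$ lines, and every other pencil has at most $cd$, where $c<4$ is an absolute constant. The bound $4d$, attained only by the Hesse pencil, persists if the non-linear components of multiplicity at least three are counted too. Nothing is assumed about the base, and no fiber is required to be completely reducible.
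\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal P$ be a pencil of curves of degree $d>1$ in the complex projective plane whose generic fiber is irreducible. A fiber is \emph{completely reducible} if all its components are lines, and \emph{special} if each of its components is a line or is multiple. The Hesse pencil, spanned in suitable coordinates by $x^3+y^3+z^3$ and $xyz$, has four completely reducible fibers. Such fibers govern the resonance and characteristic varieties of line arrangements, see \cite{FY,Di}.

Pereira and Yuzvinsky \cite{PY} bounded the number of completely reducible fibers by five. Stipins \cite{St} lowered this to four for pencils with $d^2$ base points. The main theorem of Yuzvinsky \cite{Yu} states that a pencil with three completely reducible fibers has at most one further special fiber, and that if it has one, then the four fibers form a $(4,d)$-net. In the preprint \cite{BK}, Bassa and Ki\c{s}isel announced that the only such net is the one of the Hesse pencil. Fibers whose components have bounded degree are counted in \cite{CL,Su}.

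The results on completely reducible and special fibers say nothing about a fiber once it has a single reduced non-linear component. In this note we count components instead of fibers. Let $n$ be the number of lines in all the fibers of $\mathcal P$, counted with multiplicities. The best earlier bound we know of is $n\le 6d-6$, which follows from \cite{PY} (see Lemma \ref{inflection}). We prove that
$$n\le 3d+a_{\max}\le 4d,$$
where $a_{\max}$ is the largest number of lines in one fiber. In every degree $d\ge3$ the first inequality is optimal up to the additive constant $4$. We then show that the Hesse pencil is separated from all the others by a gap proportional to the degree: there is an absolute constant $c<4$ such that
$$n\le cd\quad\text{unless $\mathcal P$ is the Hesse pencil.}$$
Thus no other pencil has four fibers that are even close to being completely reducible. Finally, the bound $4d$ still holds, with the same unique extremal pencil, if we add to $n$ the degrees of the non-linear components of multiplicity at least three, taken with their multiplicities. These results are collected in Theorem \ref{main}.

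Two things are left open. The constant $c$ comes from a compactness argument and we do not compute it. Also, if non-linear components of multiplicity exactly two are counted with their multiplicities, then we obtain the bound $5d$ rather than $4d$. This is enough to bound the number of special fibers by four. But we identify a pencil having four special fibers with the Hesse pencil only when those fibers have no such double component. In particular we recover the second assertion of Yuzvinsky's theorem only in that case. The results of \cite{St,Yu,BK} are not used.

The proof starts by choosing a Hermitian metric in which the lines are balanced. This normalization goes back to Kempf and Ness \cite{KN}, Barthe \cite{Ba} and Forster \cite{Fo}. Normalizations of this kind, followed by an estimate of squared inner products, were applied to Sylvester--Gallai problems in \cite{DSW} and to Hirzebruch's quadratic form in \cite{BP}. In Section 3 we use an approximate form of the constancy of the cross-ratio in a $4$-net \cite{KNP}, and the dimension count for mutually unbiased bases \cite{WF}. Section 4 treats multiple components by means of Hessians, the tool of \cite{St,Yu}, and of contraction with a radial vector field, as in \cite{PY}.

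\section{Lines in a pencil of curves}

The same letter denotes a curve and its equation, and we regard $\mathcal P$ also as a two-dimensional space of forms. Every pencil has degree $d>1$ and irreducible generic fiber. Hence distinct fibers have no common component and the base $B$ is finite. If $C$ is an irreducible component of a fiber, then $\mu(C)$ is its multiplicity in that fiber. Let $\mathcal A$ be the finite set of lines contained in fibers, and put
$$a(F)=\sum_{\ell\subset F}\mu(\ell),\qquad n=\sum_{\ell\in\mathcal A}\mu(\ell).$$
We write $m_P$ for multiplicity and $I_P$ for intersection multiplicity at a point $P$.

\begin{lemma}\label{polar}
Let $F_1,F_2$ span $\mathcal P$, let $P$ be a point, and let $\partial_P$ be the derivative along a vector representing $P$. Then
$\Pi_P=F_2\,\partial_PF_1-F_1\,\partial_PF_2$
is not zero. It is divisible by $C^{\mu(C)-1}$ for every component $C$ of a fiber, and by $\ell^{\mu(\ell)}$ for every $\ell\in\mathcal A$ through $P$. In particular $\sum_{\ell\ni P}\mu(\ell)\le 2d-1$.
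\end{lemma}

\begin{proof}
If $\Pi_P=0$, then $F_1/F_2$ is constant on the lines through $P$, and the generic fiber contains a line. This is impossible. A change of basis of $\mathcal P$ multiplies $\Pi_P$ by a constant, so we may assume that the component in question lies in $F_1$. The divisibility is then clear, since $\partial_P\ell=0$ for $\ell\ni P$.
\end{proof}

For the rest of the section we fix distinct fibers $F_1,\dots,F_k$, put $a_i=a(F_i)$ and $a=\sum a_i$, and assume that $a>3d$. Let $\mathcal A_i$ be the set of lines of $F_i$. Sums over lines are now taken over $\bigcup\mathcal A_i$.

Let $V$ be the space of linear forms. Given a Hermitian metric on $V$, we represent lines by unit vectors and denote by $\pi_\ell$ the orthogonal projection onto $\mathbb C\ell$. The operator $u_\ell=\pi_\ell-\frac13I$ lies in the $8$-dimensional Euclidean space of traceless Hermitian operators, with the product $u\cdot u'=\tr(uu')$. We have
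\begin{equation}\label{uu}
u_\ell\cdot u_{\ell'}=|(\ell,\ell')|^2-\tfrac13 .
\end{equation}
Put $U_i=\sum_{\ell\in\mathcal A_i}\mu(\ell)u_\ell$. We call the metric \emph{balanced} if $\sum U_i=0$. The next lemma is an instance of the normalization of \cite{KN,Ba,Fo}.

\begin{lemma}\label{balanced}
A balanced metric exists.
\end{lemma}

\begin{proof}
Fix a reference metric and consider $\varphi(h)=\sum\mu(\ell)\log h(\ell,\ell)$ on the positive Hermitian forms $h$ of determinant $1$. The critical points of $\varphi$ are the balanced metrics. So it suffices to show that $\varphi$ is not bounded above on any unbounded sequence of such forms; then it has a minimum.

Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of the terms of the sequence. We may assume that $\lambda_1/\lambda_3\to\infty$ and that the orthonormal eigenbases converge to $e_1,e_2,e_3$. Let $j(\ell)$ be the least $j$ with $(\ell,e_j)\ne0$, and let $n_j$ be the total multiplicity of the lines with $j(\ell)=j$. Then $n_3\le d<a/3$, and $n_2+n_3<2d<2a/3$ by Lemma \ref{polar}. Since $h(\ell,\ell)/\lambda_{j(\ell)}$ is bounded away from $0$, up to an additive constant $\varphi(h)$ is at least
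$$\sum n_j\log\lambda_j=\Bigl(n_1-\frac a3\Bigr)\log\frac{\lambda_1}{\lambda_2}+\Bigl(\frac a3-n_3\Bigr)\log\frac{\lambda_2}{\lambda_3}.$$
This tends to $+\infty$.
\end{proof}

We need the same construction in dimension two. For a unit vector $\alpha$ of a Hermitian plane put $x_\alpha=\sqrt2\,(\pi_\alpha-\frac12I)$. This identifies the projective line with the unit sphere of $\mathbb R^3$, and
\begin{equation}\label{xx}
x_\alpha\cdot x_\beta=2|(\alpha,\beta)|^2-1,\qquad |x_\alpha-x_\beta|=2|\alpha\wedge\beta|.
\end{equation}
Fix $P\in B$ and apply this to the plane $V_P\subset V$ of forms vanishing at $P$. For lines $\ell,\ell'$ through $P$ we obtain
\begin{equation}\label{ux}
6\,u_\ell\cdot u_{\ell'}=1+3\,x_\ell\cdot x_{\ell'}.
\end{equation}
Put
$$w_i=\sum_{P\in\ell\in\mathcal A_i}\mu(\ell),\qquad X_i=\sum_{P\in\ell\in\mathcal A_i}\mu(\ell)x_\ell,$$
so that $|X_i|\le w_i$, and
$$J(P)=\sum_{\ell\ni P}\mu(\ell)I_P(\ell,F),\quad N(P)=\sum_{i\ne j}w_iw_j,\quad \delta(P)=J(P)+\sum_{i\ne j}X_i\cdot X_j.$$
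Sums over $i\neq j$ run over ordered pairs. In each term of $J(P)$, $F$ is any fiber not containing $\ell$; all such fibers have proportional restrictions to $\ell$. We call $P$ \emph{uniform} if all the fibers of $\mathcal P$ have the same multiplicity at $P$.

\begin{lemma}\label{local}
We have $\delta(P)\ge0$ for every $P\in B$. Moreover:

(i) if $P$ is uniform of multiplicity $e$, then $w_i\le e$, $J(P)\ge e\sum w_i$, and
$$\delta(P)\ge\sum_i\bigl(ew_i-|X_i|^2\bigr)+\Bigl|\sum_iX_i\Bigr|^2;$$

(ii) if $P$ is not uniform, then $N(P)\le2J(P)$.
\end{lemma}

\begin{proof}
Statement (i) follows from $I_P(\ell,F)\ge e$ and from the identity $\sum_{i\ne j}X_i\cdot X_j=|\sum X_i|^2-\sum|X_i|^2$. It implies $\delta(P)\ge0$ for uniform $P$.

Let $P$ be non-uniform, and let $e$ be the least multiplicity of a fiber at $P$. Then exactly one fiber $F_*$ has multiplicity greater than $e$, and all the others have the same tangent cone. If $F_*=F_i$, put $w_*=w_i$ and $X_*=X_i$. If $F_*$ is not among the $F_i$, put $w_*=0$ and $X_*=0$. Let $w$ and $Y$ be the sums of the remaining $w_i$ and $X_i$ respectively.

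The lines counted by $w$ are distinct, and each divides the common tangent cone with at least its multiplicity. Hence $w\le e$ and $m_P(F_*)\ge\max(w_*,w)$. Computing $I_P(\ell,F)$ with $F=F_*$ whenever $\ell\not\subset F_*$, we get
$$J(P)\ge w_*w+w\max(w_*,w).$$
Thus $N(P)\le2w_*w+w^2\le2J(P)$. Furthermore $|Y|\le w$ and
$$\sum_{i\ne j}X_i\cdot X_j\ge|Y|^2-2w_*|Y|-w^2.$$
The right-hand side is at least $-2w_*w$ if $w_*\ge w$, and at least $-w_*^2-w^2$ if $w_*<w$. In both cases it is at least $-J(P)$.
\end{proof}

\begin{prop}\label{identity}
Put
\begin{equation}\label{E}
E=\sum_ia_i(3d-a+a_i)=a(4d-a)-\sum_ia_i(d-a_i).
\end{equation}
For a balanced metric we have
$$E=\sum_{P\in B}\bigl(3J(P)-N(P)\bigr)=6\sum_i|U_i|^2+3\sum_{P\in B}\delta(P).$$
In particular $E\ge0$.
\end{prop}

\begin{proof}
By B\'ezout's theorem $\sum J(P)=ad$. Two lines of different fibers meet at a base point, so $\sum N(P)=\sum_{i\ne j}a_ia_j$. This gives the first equality. Summing \eqref{ux} over all such pairs of lines, with multiplicities, we get
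$$-6\sum_i|U_i|^2=6\sum_{i\ne j}U_i\cdot U_j=\sum_{P\in B}\bigl(N(P)+3\delta(P)-3J(P)\bigr).$$
This gives the second.
\end{proof}

\begin{cor}\label{3d}
Every pencil satisfies $n\le3d+\max_Fa(F)\le4d$.
\end{cor}

\begin{proof}
We may assume $n>3d$. Take for $F_i$ all the fibers that contain a line, so that $a=n$. Since $E\ge0$, we have $3d-n+a_i\ge0$ for some $i$.
\end{proof}

\section{Pencils with almost $4d$ lines}

We keep the notation of Section 2 and take $k=4$. Put
$$\varepsilon(P)=\delta(P)+3J(P)-N(P).$$
At a uniform point of multiplicity $e$ we have
\begin{equation}\label{JN}
3J(P)-N(P)=3\Bigl(J(P)-e\sum w_i\Bigr)+\sum_{i\ne j}w_i(e-w_j),
\end{equation}
and all the terms on the right are non-negative. At a non-uniform point $\varepsilon(P)\ge J(P)$ by Lemma \ref{local}. So $\varepsilon(P)\ge0$ always. For a balanced metric, $\sum\varepsilon(P)\le\frac43E$ by Proposition \ref{identity}.

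We record the cross-ratio of the four fibers as follows. For $\{i,j,p,q\}=\{1,2,3,4\}$ put
$$\theta_{ij}=\frac{|F_i\wedge F_j|\,|F_p\wedge F_q|}{|F_1\wedge F_2|\,|F_3\wedge F_4|+|F_1\wedge F_3|\,|F_2\wedge F_4|+|F_1\wedge F_4|\,|F_2\wedge F_3|}.$$
These numbers depend neither on the equations of the fibers nor on the norm on the one-dimensional space $\Lambda^2\mathcal P$.

In this section we work with sequences and omit their index. We shall use the following fact twice, in two and in three variables.

\smallskip
$(*)$ \emph{Let $g$ be a product of $e$ unit linear forms. If the distribution of the factors of $g$, a probability measure on the dual projective space, converges weakly to $\sigma$, then $\frac1e\log|g|$ converges to $\int\log|\alpha|\,d\sigma(\alpha)$ in $L^1$ of the unit sphere.}
\smallskip

Indeed, the unitary group acts transitively on unit forms and continuously on $L^1$. So $\alpha\mapsto\log|\alpha|$ is a continuous map from a compact space to $L^1$.

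The first step is to show that where $\varepsilon(P)$ is small, the cross-ratio nearly determines the angles between the lines. The estimate must not depend on the multiplicity of $P$.

\begin{lemma}\label{angles}
For every $\eta>0$ there is $\eta'>0$, depending only on $\eta$, such that $\varepsilon(P)<\eta'J(P)$ implies, for all $i\ne j$,
$$\sum_{P\in\ell\in\mathcal A_i}\ \sum_{P\in\ell'\in\mathcal A_j}\mu(\ell)\mu(\ell')\,\bigl|x_\ell\cdot x_{\ell'}-(1-4\theta_{ij})\bigr|\le\eta J(P).$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\varepsilon(P)/J(P)\to0$. We pass to subsequences freely. Eventually $P$ is uniform, say of multiplicity $e$, and we may assume that $w_1$ is the largest of the $w_i$. By \eqref{JN}, we have $J(P)\sim e\sum w_i$, and $w_1(e-w_j)=o(ew_1)$ for $j\ne1$. Hence $w_i/e\to1$ for every $i$, and $J(P)\sim4e^2$.

Identify each $V_P$ isometrically with the dual of $\mathbb C^2$. By Lemma \ref{local}(i), $X_i/e\to x_i$, where the $x_i$ are unit vectors with $\sum x_i=0$. Write $x_i=x_{\alpha_i}$. Then
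\begin{equation}\label{cluster}
\sum_{P\in\ell\in\mathcal A_i}\mu(\ell)|x_\ell-x_i|^2=2(w_i-X_i\cdot x_i)=o(e).
\end{equation}
Let $f_i$ be the tangent cone of $F_i$ at $P$, a binary form of degree $e$. All but $o(e)$ of its factors come from the lines of $\mathcal A_i$. So the distribution of its factors tends to the point mass at $\alpha_i$. Normalize $f_i$ to have norm $1$ in $L^2$ of the unit sphere of $\mathbb C^2$. We claim that
\begin{equation}\label{overlap}
\lim|(f_i,f_j)|\le|(\alpha_i,\alpha_j)|.
\end{equation}

If $e$ is constant, then $f_i$ tends to a multiple of $\alpha_i^e$, and the limit equals $|(\alpha_i,\alpha_j)|^e$. Let $e\to\infty$. We may assume that $\alpha_i$ and $\alpha_j$ are not proportional. Choose $0<\tau<1$ so that the subsets $K_i=\{|\alpha_i|\ge\tau\}$ and $K_j=\{|\alpha_j|\ge\tau\}$ of the sphere are disjoint. Let $g$ be a scalar multiple of $f_i$ that is a product of unit forms. By the inequality of arithmetic and geometric means, $|g|^{1/e}\le\tau+o(1)$ uniformly outside $K_i$. By $(*)$, the mean of $\frac1e\log|g|$ over $K_i$ tends to the mean of $\log|\alpha_i|$, which exceeds $\log\tau$. Jensen's inequality then gives $\liminf\|g\|^{1/e}>\tau$. Hence $f_i\to0$ uniformly outside $K_i$. The same holds for $j$, so $(f_i,f_j)\to0$. This proves \eqref{overlap}.

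Since $P$ is uniform, taking the part of degree $e$ in an affine chart centered at $P$ is an injective linear map on $\mathcal P$. So the $f_i$ span a Hermitian plane, and $\theta_{ij}$ can be computed from the $f_i$. Identify this plane with $\mathbb C^2$ and put $y_i=\lim x_{f_i}$. By \eqref{xx} and \eqref{overlap}, $y_i\cdot y_j\le x_i\cdot x_j$. Therefore $|\sum y_i|^2\le|\sum x_i|^2=0$. It follows that $\sum y_i=0$ and that $y_i\cdot y_j=x_i\cdot x_j$ for all $i,j$.

Four unit vectors with zero sum satisfy $|y_i-y_j|=|y_p-y_q|$ and $\sum_j|y_1-y_j|^2=8$. By \eqref{xx}, $\theta_{ij}\to\frac18|y_i-y_j|^2$, that is, $1-4\theta_{ij}\to x_i\cdot x_j$. Together with \eqref{cluster}, this shows that the sum in the statement is $o(e^2)=o(J(P))$, a contradiction.
\end{proof}

\begin{prop}\label{limit}
Consider a sequence of pencils with $n/d\to4$. Eventually exactly four fibers $F_1,\dots,F_4$ have $a(F_i)>d/2$, and $a(F_i)/d\to1$. Choose coordinates that are orthonormal for a metric balanced for these four fibers. Then along a subsequence the distribution of the lines of $F_i$, taken with multiplicities, converges to the uniform measure on the three sides of a triangle $T_i$. Distinct sides of one triangle are orthogonal, and sides $\ell,\ell'$ of different triangles satisfy $|(\ell,\ell')|^2=\frac13$.
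\end{prop}

\begin{proof}
Apply Proposition \ref{identity} to all the fibers that contain a line. It gives
$$\sum_Fa(F)(d-a(F))\le n(4d-n)=o(d^2).$$
Hence $\sum_F\min(a(F),d-a(F))=o(d)$, which implies the first assertion.

From now on we use only $F_1,\dots,F_4$. For them $E=o(d^2)$ by \eqref{E}, so $U_i/d\to0$ and $\sum\varepsilon(P)=o(d^2)$. We may assume that the $\theta_{ij}$ converge and that the distributions of lines converge to probability measures $\sigma_i$. Then
\begin{equation}\label{center}
\int u_\ell\,d\sigma_i(\ell)=0.
\end{equation}

Fix $i\neq j$ and $\eta>0$, and add the left-hand sides in Lemma \ref{angles} over all $P\in B$. The points with $\varepsilon(P)<\eta'J(P)$ contribute at most $4\eta d^2$. Any other point contributes at most $4w_iw_j\le6J(P)\le6\varepsilon(P)/\eta'$, so together these points contribute $o(d^2)$. As $\eta$ is arbitrary, the total is $o(d^2)$. By \eqref{ux}, the continuous function $u_\ell\cdot u_{\ell'}$ is therefore constant on $\supp\sigma_i\times\supp\sigma_j$. By \eqref{center}, the constant is $0$.

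Thus the four sets $S_i=\{u_\ell:\ell\in\supp\sigma_i\}$ span mutually orthogonal subspaces of an $8$-dimensional space. By \eqref{uu}, all the $u_\ell$ have the same length, and the angle between two of them is at most $120^\circ$, with equality exactly for orthogonal forms. In view of \eqref{center}, no $S_i$ spans a line. So each $S_i$ spans a plane and lies on a circle centered at the origin.

By \eqref{center} and Carath\'eodory's theorem, the origin is in the convex hull of three points of $S_i$. The three angles between them add up to $360^\circ$, so each is $120^\circ$. Any other point of the circle makes an angle greater than $120^\circ$ with one of the three. Hence $S_i$ consists of these three points, and \eqref{center} gives them equal masses. The assertion on different triangles follows from \eqref{uu}.
\end{proof}

\begin{cor}\label{equality}
A pencil with $n=4d$ is the Hesse pencil.
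\end{cor}

\begin{proof}
Apply Proposition \ref{limit} to a constant sequence. It gives $F_i=T_i^{d/3}$. Since the generic fiber is irreducible, $d=3$. Take orthonormal coordinates with $T_1=xyz$. The three coefficients of any side of $T_2$ then have the same modulus. Multiplying the coordinates by numbers of modulus $1$, we may assume that one side is $x+y+z$. The other two have the form $x+\beta y+\gamma z$ with $|\beta|=|\gamma|=1$ and $1+\beta+\gamma=0$. So $\beta$ and $\gamma$ are the two primitive cube roots of unity, and $T_2=x^3+y^3+z^3-3xyz$.
\end{proof}

It remains to exclude pencils of large degree whose lines cluster around the sides of the triangles $T_i$. For this we use the linear dependence of the fibers away from the base.

\begin{prop}\label{bounded}
In a sequence of pencils with $n/d\to4$ the degrees are bounded.
\end{prop}

\begin{proof}
Suppose that $d\to\infty$ along a subsequence, and apply Proposition \ref{limit}. Write $T_i$ as a product of three unit forms. Write $F_i=L_iG_i$, where $L_i$ is a product of $a_i$ unit forms and $\max|G_i|=1$ on the unit sphere $S\subset\mathbb C^3$. Then $\deg G_i=o(d)$.

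Let $M_i\le0$ be the mean of $\log|G_i|$ over $S$, and choose $z_0\in S$ with $|G_i(z_0)|=1$. The function
$$\log|G_i(z)|=\deg G_i\cdot\log|z|+\log|G_i(z/|z|)|$$
is subharmonic, and its last term is non-positive. The ball of radius $2$ about $z_0$ contains the unit ball. The mean value inequality on the larger ball gives $0\le\deg G_i\cdot\log3+2^{-6}M_i$. Hence $\frac1d\log|G_i|\to0$ in $L^1(S)$. By $(*)$, after passing to a subsequence,
$$|F_i|^{1/d}\to|T_i|^{1/3}\quad\text{almost everywhere on }S.$$

There is a relation $c_1F_1+c_2F_2+c_3F_3=0$ with $\max|c_i|=1$. We may assume that $|c_i|^{1/d}\to\gamma_i$, so $\max\gamma_i=1$. At every point the largest of the three numbers $|c_iF_i|$ is at most twice the second largest. Hence, almost everywhere, the maximum of the three numbers $\gamma_i|T_i|^{1/3}$ is positive and is attained at least twice. So for some $i\ne j$ the function $|T_i/T_j|$ is constant on a set of positive measure. This is impossible, because the rational function $T_i/T_j$ is not constant.
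\end{proof}

\section{Hessians of multiple components}

We return to an arbitrary pencil and to the set $\mathcal A$ of all its lines. Put
$$\Delta=\prod_CC^{\mu(C)-1},\qquad r=\sum_{\deg C>1}(\mu(C)-1)\deg C,$$
where $C$ runs over the components of all the fibers. Then $\deg\Delta=r+n-|\mathcal A|$. If $F_1,F_2$ span $\mathcal P$, then by Lemma \ref{polar} the form
$$\omega=(F_2\,dF_1-F_1\,dF_2)/\Delta$$
has polynomial coefficients. The following inequality is implicit in \cite{PY}.

\begin{lemma}\label{inflection}
We have $n+3r\le6d-6$.
\end{lemma}

\begin{proof}
A foliation of degree $m$ on $\mathbb P^2$ that is not a pencil of lines has at most $3m$ invariant lines \cite[Section 4]{PY}. The foliation given by $\omega$ is not a pencil of lines, has degree at most $2d-2-\deg\Delta$, and leaves the lines of $\mathcal A$ invariant. Hence $n+3r\le|\mathcal A|+3\deg\Delta\le6d-6$.
\end{proof}

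A non-linear multiple component gives a second inequality.

\begin{prop}\label{multiple}
If a fiber has an irreducible component $G$ of degree $m\ge2$ and multiplicity $\mu$, then
$$n+r\le2d+\frac{2d}\mu+2m-6\le\Bigl(2+\frac4\mu\Bigr)d-6.$$
\end{prop}

\begin{proof}
The second inequality holds because $\mu m\le d$. Let $F_1=G^\mu K$ be the fiber containing $G$, let $F_2$ be another fiber, and let $H$ be the Hessian of $G$. Put
$$\Delta'=\Delta/G^{\mu-1},\qquad D=\Delta'\prod_{\ell\in\mathcal A}\ell.$$
Then $\deg D=n+r-(\mu-1)m$, and none of $D,F_2,K,H$ is divisible by $G$. We shall prove that on every branch of $G$
\begin{equation}\label{branch}
\ord D\le\ord(F_2KH)+\frac2\mu\ord F_2.
\end{equation}
Summing over all branches and dividing by $m$, we then obtain
$$n+r-(\mu-1)m\le d+(d-\mu m)+(3m-6)+\frac{2d}\mu,$$
which is the first inequality.

Let $P$ be the center of the branch. If $P\notin B$, then the product of the factors of $D$ that vanish at $P$ divides $K$, and \eqref{branch} is clear. So let $P\in B$. Take affine coordinates $x,y$ centered at $P$ such that the branch is tangent to $y=0$. Put $p=\ord x$ and $q=\ord y$, so that $p<q<\infty$.

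Write $\omega=A_1dx+A_2dy$ and $R=xA_1+yA_2$. By Euler's formula, $\Delta R$ is a constant multiple of $\Pi_P$. So Lemma \ref{polar} gives
\begin{equation}\label{R}
R=W\prod_{P\in\ell\in\mathcal A}\ell
\end{equation}
for some polynomial $W$. Also
\begin{equation}\label{modG}
\Delta'\omega\equiv\mu F_2K\,dG\pmod G.
\end{equation}

Denote by a dot the derivative with respect to a parameter of the branch. On the branch, $(G_x,G_y)=\rho\cdot(-\dot y,\dot x)$ for a function $\rho$ of order $\kappa=\ord G_y-p+1$. We have $\kappa=0$ if $G$ is smooth at $P$, and $\kappa\ge1$ otherwise. On the branch $H$ equals, up to a non-zero constant,
$$G_{xx}G_y^2-2G_{xy}G_xG_y+G_{yy}G_x^2=-\rho^3(\dot x\ddot y-\dot y\ddot x).$$
Thus $\ord H=3\kappa+p+q-3$, while $\ord(xG_x+yG_y)=\kappa+p+q-1$. Now \eqref{R} and \eqref{modG} yield
$$\ord D=\ord(F_2KH)+2-2\kappa-\ord W.$$
This proves \eqref{branch} unless $G$ is smooth at $P$ and $\ord W\le1$. In that case it suffices to show that $\ord F_2\ge\mu$.

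Give $x,dx$ the weight $1$ and $y,dy$ a weight $t\in\{1,q\}$, and put $\xi=x\partial_x+ty\partial_y$. We claim that $t$ can be chosen so that the lowest weight part of $\omega$ vanishes on $\xi$. Let $\nu=\min(m_P(A_1),m_P(A_2))$. If $m_P(R)>\nu+1$, then $t=1$ works.

Suppose that $m_P(R)=\nu+1$, and write the branch as $y=g(x)$, where $g$ has order $q\geq 2$. By \eqref{modG}, $A_1+g'A_2=0$ on the branch. Hence $R=(g-xg')A_2$ there, and
$$\ord R=q+\ord A_2\ge q+\nu.$$
On the other hand, $\ord W\le1$ implies $\ord W=m_P(W)$. So by \eqref{R}, $\ord R$ equals $\nu+q$ if the line $y=0$ belongs to $\mathcal A$, and $\nu+1$ otherwise. We conclude that this line belongs to $\mathcal A$ and that $\ord A_2=\nu$. In particular $y$ divides $R$, hence also $A_1$. For $t=q$ we therefore have, up to terms of higher weight,
$$xA_1=b_1x^\nu y,\qquad yA_2=b_2x^\nu y,\qquad b_2\ne0.$$
The relation $A_1+g'A_2=0$ gives $b_1+qb_2=0$. This proves the claim.

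By the claim, the lowest weight part of $\Delta\omega=F_2\,dF_1-F_1\,dF_2$ vanishes on $\xi$. Let $f_i$ be the lowest weight part of $F_i$, of weight $t_i$. The value of $f_2\,df_1-f_1\,df_2$ on $\xi$ is $(t_1-t_2)f_1f_2$. If $t_1\ne t_2$, then this form is non-zero and is the lowest weight part of $\Delta\omega$, a contradiction. Hence $\ord F_2\ge t_2=t_1\ge\mu$, as required.
\end{proof}

\section{The main result}

For $j\ge2$ put $s_j=\sum\mu(C)\deg C$, where the sum is over the components of fibers that are lines or have multiplicity at least $j$. A special fiber contributes $d$ to $s_2$.

\begin{thm}\label{main}
There is an absolute constant $c<4$ such that every pencil $\mathcal P$ of complex plane curves of degree $d>1$ with irreducible generic fiber has the following properties.

(i) If a fiber with the largest number of lines is removed, then the other fibers contain at most $3d$ lines together, counted with multiplicities. In particular $n\le4d$.

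(ii) If $\mathcal P$ is not the Hesse pencil, then $n\le cd$.

(iii) We have $n+r\le4d$ and $s_3\le4d$. In each inequality, equality holds if and only if $\mathcal P$ is the Hesse pencil. Moreover $s_2<5d$.
\end{thm}

\begin{proof}
Statement (i) is Corollary \ref{3d}.

If no constant $c<4$ satisfies (ii), then there is a sequence of pencils other than the Hesse pencil with $n/d\to4$. By Proposition \ref{bounded} their degrees are bounded, so eventually $n=4d$. This contradicts Corollary \ref{equality}.

We prove (iii). The Hesse pencil has $n=12=4d$, and every other pencil has $n<4d$. If $r=0$, then $n+r=s_2=s_3=n$ and we are done. Let $r>0$. Proposition \ref{multiple} with $\mu\ge2$ gives $n+r\le4d-6$. With Lemma \ref{inflection} we get
$$s_2\le n+2r=\tfrac12(n+r)+\tfrac12(n+3r)\le5d-6.$$
If no non-linear component has multiplicity at least three, then $s_3=n<4d$. Otherwise Proposition \ref{multiple} gives $n+r\le\frac{10}3d-6$. Since $\mu\le\frac32(\mu-1)$ for $\mu\ge3$, we obtain
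$$s_3\le n+\tfrac32r=\tfrac34(n+r)+\tfrac14(n+3r)\le4d-6.$$
This completes the proof.
\end{proof}

Counting whole fibers, we obtain the following.

\begin{cor}
A pencil has at most four special fibers. If it is not the Hesse pencil, then at most three of its fibers contain more than $cd/4$ lines, and at most three of its fibers consist of lines and of curves of multiplicity at least three.
\end{cor}

\begin{example}
For $d\ge3$ consider Ruppert's net \cite{Ru}
$$\lambda_0x(y^{d-1}-z^{d-1})+\lambda_1y(z^{d-1}-x^{d-1})+\lambda_2z(x^{d-1}-y^{d-1}),$$
whose generic member is irreducible. If $\zeta^{d-1}=1$, then a member contains the line $x=\zeta y$ exactly when $\lambda_1=\zeta\lambda_0$, and similarly for the other two pairs of variables. So a generic pencil in this net has at least $3d-3$ fibers that contain a line. Hence the number $3d$ in Theorem \ref{main}(i) cannot be replaced by $3d-5$ in any degree $d\ge3$.
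\end{example}

\begin{example}
Let $y_1,y_2,z$ be coordinates and put $y_3=-y_1-y_2$. The pencil spanned by $y_1y_2y_3$ and $z(y_1y_2+y_1y_3+y_2y_3+z^2)$ also contains $\prod(y_i+z)$ and $\prod(y_i-z)$. This gives ten lines, so $c\ge10/3$.
\end{example}

We have not been able to answer the following questions.

\medskip
{\bf Problem 1.} What is the best value of $c$? Is $n-3d$ bounded above?

\medskip
{\bf Problem 2.} Is $s_2<4d$ for every pencil other than the Hesse pencil? In particular, is the Hesse pencil the only one with four special fibers?

\medskip
By Theorem \ref{main}, a counterexample to Problem 2 must have a non-linear component of multiplicity exactly two.

\end{document}
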